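\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}
\usepackage[left=3.5cm, right=3.5cm]{geometry}

\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem*{HS}{The Haagerup--St\o rmer conjecture (HSC)}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
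\newcommand{\id}{\operatorname{id}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Ball}{\operatorname{Ball}}

\begin{document}

\title[Pointwise inner automorphisms and generic states]{Pointwise inner automorphisms \\ and generic states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof that every pointwise inner automorphism of a type ${\rm III_1}$ factor with separable predual is an inner perturbation of a modular automorphism. This includes the theorems of Houdayer--Isono on almost periodic factors. The only result on von Neumann algebras that we use, beyond basic modular and spectral theory, is the Connes--St\o rmer transitivity theorem. We also show that it suffices to test the automorphism on one generic state.
\end{abstract}

\subjclass[2020]{46L10, 46L30, 46L36, 46L40}
\keywords{Ergodic states; Pointwise inner automorphisms; Type ${\rm III}$ factors}

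\maketitle

\section{Introduction and statement of the main results}

Throughout, von Neumann algebras have separable predual, and $R_\infty$ stands for the amenable factor of type ${\rm III_1}$.

An automorphism $\Theta$ of a von Neumann algebra $M$ is called {\bf pointwise inner} \cite{HS87} when $\Theta(\psi) = \psi \circ \Theta^{-1}$ is unitarily conjugate to $\psi$ for each normal state $\psi$. Haagerup and St\o rmer determined these automorphisms for all factors that are not of type ${\rm III_1}$ \cite{HS87, HS88}, and predicted the answer in the remaining case.

\begin{HS}[\cite{HS88}]
For an automorphism $\Theta$ of a type ${\rm III_1}$ factor $M$, the following two properties are equivalent:
\begin{enumerate}[\rm (i)]
\item $\Theta$ is pointwise inner.
\item $\Theta = \Ad(u) \circ \sigma_t^\varphi$ for some $u \in \cU(M)$, some $t \in \R$ and some faithful normal state $\varphi$.
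\end{enumerate}
\end{HS}

They proved it for $R_\infty$ in \cite{HS91}. Houdayer and Isono \cite[Theorems A and B]{HI22} obtained the first nonamenable cases: the almost periodic factors $M$ with $M \cong R_\infty \ovt M$, and the almost periodic free Araki--Woods factors of type ${\rm III_1}$. Their proof rests on Popa's singular masas \cite{Po83} and on the classification of the automorphisms of $R_\infty$ \cite{KST89}. Isono \cite{Is23} then dispensed with this classification and treated all type ${\rm III_1}$ factors with trivial bicentralizer. He uses Popa's intertwining theory, a type ${\rm III}$ version of the singular masa construction, and the results of \cite{AHHM18, Ma23} on relative bicentralizers. Finally, Houdayer and Marrakchi \cite{HM26} proved that the bicentralizer is always trivial (see also \cite{OA26, Zh26}), which together with \cite{Is23} settles the conjecture.

The purpose of this note is to give a direct proof that uses none of these results.

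\begin{letterthm}\label{thmA}
Every type ${\rm III_1}$ factor satisfies {\bf HSC}.
\end{letterthm}

A factor that absorbs $R_\infty$ is of type ${\rm III_1}$, so both main theorems of \cite{HI22} are special cases of Theorem \ref{thmA}.

We deduce Theorem \ref{thmA} from a more precise statement, which appears to be new. Write $\cS(M)$ for the space of faithful normal states on $M$ with the norm topology.

\begin{letterthm}\label{thmB}
Let $M$ be a type ${\rm III_1}$ factor and $\Theta \in \Aut(M)$. There is a dense $G_\delta$ set of states $\varphi \in \cS(M)$ with the following property: if $u \in \cU(M)$ satisfies $\Theta(\varphi) = u \varphi u^*$, then $\Theta = \Ad(u) \circ \sigma_t^\varphi$ for some $t \in \R$.
\end{letterthm}

The proofs in \cite{HS91, HI22, Is23} work with states whose centralizer is large. We work instead with {\bf ergodic} states, those for which $M_\varphi = \C 1$. There are two steps.

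In the first step, Baire's theorem provides an ergodic state $\varphi$ at which the set of intertwiners between $\psi$ and $\Theta(\psi)$ depends continuously on $\psi$ (Section \ref{sec-generic}). For $\theta = \Ad(u^*) \circ \Theta$, this continuity says that $|\varphi(\theta(v)v^*)|$ is close to $1$ for all unitaries $v$ that almost commute with $\varphi$. In the second step, we test this property on long products of modular translates of $\exp(\ri h/\sqrt n)$. As in the central limit theorem, only the second order terms survive, and we get a constant $\kappa$ such that
$$\forall h = h^* \in M, \quad \|\theta(h)\xi_\varphi - h \xi_\varphi\| \leq \kappa \, \|h \xi_\varphi - \xi_\varphi h\|.$$
This inequality forces the joint spectrum of $\sigma^\varphi$ and $\theta$ to be the graph of a character, so that $\theta$ is modular (Section \ref{sec-ergodic}).

The first step owes much to Marrakchi and Vaes \cite{MV23}, who proved that ergodic states are generic. We reprove this fact in Proposition \ref{prop-ergodic}. We keep their semicontinuity argument and their perturbation away from the point spectrum, but avoid ultrapowers and Popa's local quantization. The idea of making the conjugating unitaries depend continuously on the state occurs in \cite[Section 3]{Is23}, where Lusin's theorem is applied along a curve of states. The second step plays the role of the implication $(3) \Rightarrow (4)$ in \cite[Theorem A]{Is23}. The closest technique that we know is that of \cite{OA26}, where modular translates for an ergodic state also serve to pass between bounded elements and $\mathrm L^2$ estimates. That paper uses random sums, fourth moments and truncation, all of which become unnecessary here because we multiply unitaries.

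{\hypersetup{linkcolor=black} \tableofcontents}

\section{Preliminaries}

We refer to \cite{Ta03} for modular theory. For $a, b \in M$, $\varphi \in M_*$ and $\eta \in \mathrm L^2(M)$, put $a \varphi b = \varphi(b \, \cdot \, a)$ and $a \eta b = a J b^* J \eta$. Let $\varphi \in \cS(M)$, with vector $\xi = \xi_\varphi \in \mathrm L^2(M)^+$ and modular operator $\Delta = \Delta_\varphi$. The centralizer $M_\varphi = \{x \in M \mid x\varphi = \varphi x\}$ is the fixed point algebra of $\sigma^\varphi$, and
$$\Delta^{1/2} a \xi = \xi a, \qquad \Delta^{\ri t}(a \xi b) = \sigma_t^\varphi(a) \, \xi \, \sigma_t^\varphi(b).$$
For $v \in \cU(M)$, the vector $v \xi v^* \in \mathrm L^2(M)^+$ implements $v \varphi v^*$. Hence
\begin{equation}\label{eq-norm}
\|v \varphi v^* - \varphi\| \leq 2 \|v \xi - \xi v\|.
\end{equation}

\subsection{The space of faithful normal states}

Fix $\varphi \in \cS(M)$. A normal state $\psi$ is faithful if and only if $\min \{\psi(x) \mid 0 \leq x \leq 1, \ \varphi(x) \geq 1/n\} > 0$ for all $n \geq 1$. These are open conditions on $\psi$. Thus $\cS(M)$ is a $G_\delta$ subset of the complete metric space of normal states, and is therefore a Baire space. We will need the transitivity theorem.

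\begin{thm}[{\cite[Theorem 4]{CS76}}]\label{thm-CS}
If $M$ is a type ${\rm III_1}$ factor and $\varphi, \psi \in \cS(M)$, there are $u_n \in \cU(M)$ such that $\|u_n \psi u_n^* - \varphi\| \to 0$.
\end{thm}

\subsection{Ergodic states}\label{subsec-ergodic}

Let $\varphi \in \cS(M)$ be ergodic. The next two lemmas are known (see \cite[Lemma 2.1]{MV23} and \cite[Section 2.2]{Co72}), and we recall their proofs.

\begin{lem}\label{lem-mixing}
There is a sequence $(t_k)_k$ in $\R$ such that $\Delta^{\ri t_k}$ converges weakly to the projection onto $\C \xi$. Moreover, $\sigma_{t_k}^\varphi(x) \to \varphi(x) 1$ $\sigma$-weakly for all $x \in M$.
\end{lem}

\begin{proof}
Let $\lambda > 0$ and $y \in M$, and let $x$ be a $\sigma$-weak cluster point of the averages $\frac1T \int_0^T \lambda^{-\ri t} \sigma_t^\varphi(y) \, \mathrm dt$ as $T \to \infty$. By the mean ergodic theorem, $x \xi$ is the projection of $y \xi$ onto $\ker(\Delta - \lambda)$. So $\sigma_t^\varphi(x) = \lambda^{\ri t} x$, and ergodicity gives $x^*x = xx^* = \|x\|^2 1$. Then $\|x\| = \|x^* \xi\| = \|\Delta^{1/2} x \xi\| = \lambda^{1/2} \|x\|$. Thus $x = 0$ if $\lambda \neq 1$, while $x \in \C 1$ if $\lambda = 1$. It follows that $\Delta$ has no eigenvector in $\xi^\perp$.

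By Wiener's lemma, $\frac{1}{2T} \int_{-T}^T |\langle \Delta^{\ri t} \eta, \zeta \rangle|^2 \, \mathrm dt \to 0$ for all $\eta, \zeta \in \xi^\perp$. Since $\xi^\perp$ is separable, this yields the sequence $(t_k)_k$. The last assertion holds because $\xi$ is separating.
\end{proof}

Let $\theta \in \Aut(M)$ satisfy $\theta(\varphi) = \varphi$. Then $\theta$ commutes with $\sigma^\varphi$, so the unitary $U : x \xi \mapsto \theta(x) \xi$ commutes with $\Delta$. Let $\Sigma \subset \R_{>0} \times \bT$ be the support of the joint spectral measure of $(\Delta, U)$. For $x \in M$, let $\Sp(x)$ be the support of the scalar spectral measure of the vector $x \xi$. These sets are the Arveson spectra for the action $(t, n) \mapsto \sigma_t^\varphi \circ \theta^n$ of $\R \times \Z$, and they obey the usual rules \cite[Section XI.1]{Ta03}:
\begin{itemize}
\item $\Sp(\sigma_t^\varphi(x)) = \Sp(x)$, $\Sp(x^*) = \Sp(x)^{-1}$ and $\Sp(xy) \subset \overline{\Sp(x) \Sp(y)}$.
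\item A point lies in $\Sigma$ if and only if each of its neighborhoods contains $\Sp(x)$ for some nonzero $x \in M$.
\end{itemize}

\begin{lem}\label{lem-group}
$\Sigma$ is a closed subgroup of $\R_{>0} \times \bT$.
\end{lem}

\begin{proof}
The set $\Sigma$ is closed, nonempty and stable under inversion. If $x, y \in M$ are nonzero, then $\|\sigma_{t_k}^\varphi(x) y \xi\|^2 \to \varphi(x^*x) \varphi(y^*y) > 0$ by Lemma \ref{lem-mixing}. So for large $k$, the element $\sigma_{t_k}^\varphi(x) y$ is nonzero and has its spectrum in $\overline{\Sp(x) \Sp(y)}$. Hence $\Sigma$ is stable under products.
\end{proof}

\section{Generic states}\label{sec-generic}

Let $M$ be a von Neumann algebra and $\Theta \in \Aut(M)$. For $\psi \in \cS(M)$ and $\omega \in M_*$, set
$$K_\Theta(\psi) = \{x \in \Ball(M) \mid \Theta(\psi) x = x \psi\}, \qquad f_{\Theta, \omega}(\psi) = \max_{x \in K_\Theta(\psi)} |\omega(x)|.$$
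The maximum exists since $K_\Theta(\psi)$ is $\sigma$-weakly compact and contains $0$. Note that $K_{\id}(\psi) = \Ball(M_\psi)$.

\begin{df}
A state $\varphi \in \cS(M)$ is {\bf generic for} $\Theta$ if $f_{\Theta, \omega}$ is continuous at $\varphi$ for all $\omega \in M_*$.
\end{df}

The following lemma is an instance of the generic continuity of semicontinuous maps \cite{Fo51}. Compare \cite[Lemma 2.4]{MV23}.

\begin{lem}\label{lem-generic}
The states that are generic for $\Theta$ form a dense $G_\delta$ subset of $\cS(M)$.
\end{lem}

\begin{proof}
If $\psi_n \to \psi$ in norm and $x_n \in K_\Theta(\psi_n)$ converges $\sigma$-weakly to $x$, then
$$\forall y \in M, \quad \Theta(\psi)(xy) = \lim_n \Theta(\psi_n)(x_n y) = \lim_n \psi_n(y x_n) = \psi(yx),$$
that is, $x \in K_\Theta(\psi)$. By compactness of $\Ball(M)$, the sets $\{f_{\Theta, \omega} \geq r\}$, $r \in \Q$, are therefore closed. Their boundaries are nowhere dense, and $f_{\Theta, \omega}$ is continuous at every point outside these boundaries. So its points of continuity form a dense $G_\delta$ set. Since $|f_{\Theta, \omega} - f_{\Theta, \omega'}| \leq \|\omega - \omega'\|$, it remains to intersect these sets over a dense sequence of $\omega \in M_*$.
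\end{proof}

\begin{prop}\label{prop-ergodic}
Let $M$ be a type ${\rm III_1}$ factor. If $\varphi \in \cS(M)$ is generic for $\id$, then $\varphi$ is ergodic.
\end{prop}

\begin{proof}
Suppose that $p \in M_\varphi$ is a projection with $s = \varphi(p) \in (0, 1)$. As $M$ is a type ${\rm III}$ factor, we can write $M = \mathbf M_2(\C) \otimes \mathbf M_2(\C) \otimes N$ with $p = e_{11} \otimes 1 \otimes 1$. Put $\psi = \rho \otimes \rho \otimes \psi_N$, where $\rho$ has density $\operatorname{diag}(s, 1 - s)$ and $\psi_N \in \cS(N)$. Let $q \in \mathbf M_2(\C) \otimes \mathbf M_2(\C) \subset M$ be the projection onto the symmetric tensors. Then
$$p, q \in M_\psi, \qquad \psi(p) = \varphi(p), \qquad pq \neq qp.$$
Theorem \ref{thm-CS}, applied in $pMp$ and in $p^\perp M p^\perp$, gives unitaries $u_n \in M$ commuting with $p$ such that $u_n \psi u_n^* \to \varphi$.

Since $\Delta_\psi$ has only countably many eigenvalues, we can choose positive numbers $\lambda_n \to 1$ that are not eigenvalues. Let $\psi_n$ be the state proportional to $(q + \lambda_n q^\perp) \psi$. Then $\psi_n \to \psi$ and $\sigma_t^{\psi_n} = \Ad(q + \lambda_n^{\ri t} q^\perp) \circ \sigma_t^\psi$. For $x \in M_{\psi_n}$ we get $\sigma_t^\psi(q x q^\perp) = \lambda_n^{\ri t} \, q x q^\perp$, whence $q x q^\perp = 0$. The same applies to $x^*$, so $M_{\psi_n}$ commutes with $q$.

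Put $w = 2p - 1 \in \cU(M_\varphi)$ and $\omega = \varphi(w \, \cdot \,)$, so that $f_{\id, \omega}(\varphi) = 1$. Since $\varphi$ is generic and $u_n \psi_n u_n^* \to \varphi$, there are $x_n \in \Ball(M_{\psi_n})$ with $\varphi(w u_n x_n u_n^*) \to 1$. As $u_n$ commutes with $w$ and $u_n \psi u_n^* \to \varphi$, this gives $\psi(w x_n) \to 1$. Hence
$$\|(x_n - w) \xi_\psi\|^2 \leq 2 - 2 \operatorname{Re} \psi(w x_n) \to 0.$$
Thus $x_n \to w$ strongly and $w$ commutes with $q$, contradicting $pq \neq qp$.
\end{proof}

\section{Automorphisms preserving an ergodic state}\label{sec-ergodic}

In this section, $\varphi \in \cS(M)$ is ergodic and $\theta \in \Aut(M)$ satisfies $\theta(\varphi) = \varphi$. We keep the notation of Subsection \ref{subsec-ergodic}. For $v \in \cU(M)$, put
$$A(v) = \langle v \xi v^*, \xi \rangle = 1 - \tfrac12 \|v \xi - \xi v\|^2, \qquad B(v) = |\varphi(\theta(v) v^*)|.$$
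Let $\cC \subset [0, 1]^2$ be the closure of $\{(A(v), B(v)) \mid v \in \cU(M)\}$.

\begin{lem}\label{lem-gaussian}
The set $\cC$ has the following properties.
\begin{enumerate}[\rm (i)]
\item It is stable under coordinatewise multiplication.
\item If $h = h^* \in M$, $\alpha = \|h \xi - \xi h\|$ and $\beta = \|\theta(h) \xi - h \xi\|$, then $(e^{-\alpha^2/2}, e^{-\beta^2/2}) \in \cC$.
\end{enumerate}
\end{lem}

\begin{proof}
$(\rm i)$ Let $v, w \in \cU(M)$. Along the sequence $(t_k)_k$ of Lemma \ref{lem-mixing},
\begin{align*}
A(v \, \sigma_{t_k}^\varphi(w)) &= \langle \Delta^{\ri t_k}(w \xi w^*), v^* \xi v \rangle \to A(v) A(w), \\
B(v \, \sigma_{t_k}^\varphi(w)) &= \big| \varphi \big( \theta(v) \, \sigma_{t_k}^\varphi(\theta(w) w^*) \, v^* \big) \big| \to B(v) B(w).
\end{align*}
So $(A(v)A(w), B(v)B(w)) \in \cC$, and the assertion follows by taking closures.

$(\rm ii)$ As $s \to 0$, we have $A(e^{\ri s h}) = 1 - \frac12 \alpha^2 s^2 + O(s^3)$. Since $\varphi(\theta(h)) = \varphi(h)$, we also have
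$$\varphi(e^{\ri s \theta(h)} e^{-\ri s h}) = 1 - \tfrac12 c s^2 + O(s^3), \quad \text{where} \quad c = \varphi(\theta(h)^2 - 2 \theta(h) h + h^2).$$
The real part of $c$ is $\beta^2$, so $B(e^{\ri s h}) = 1 - \frac12 \beta^2 s^2 + O(s^3)$. By $(\rm i)$, the points
$$\big( A(e^{\ri h/\sqrt n})^n, \, B(e^{\ri h/\sqrt n})^n \big)$$
belong to $\cC$, and they converge to $(e^{-\alpha^2/2}, e^{-\beta^2/2})$.
\end{proof}

We arrive at a criterion for $\theta$ to be modular.

\begin{thm}\label{thm-criterion}
Assume that there is $\delta > 0$ such that
\begin{equation}\label{eq-hypothesis}
\forall v \in \cU(M), \quad \|v \xi - \xi v\| < \delta \quad \Rightarrow \quad |\varphi(\theta(v) v^*)| \geq \tfrac12.
\end{equation}
Then $\theta = \sigma_t^\varphi$ for some $t \in \R$.
\end{thm}

\begin{proof}
By \eqref{eq-hypothesis}, $\cC$ does not meet the open set $\{(a, b) \mid a > 1 - \delta^2/2, \ b < 1/2\}$. Let $h, \alpha, \beta$ be as in Lemma \ref{lem-gaussian}. If $\alpha < \delta$, then $e^{-\alpha^2/2} > 1 - \delta^2/2$, so $e^{-\beta^2/2} \geq 1/2$ and $\beta \leq 2$. Rescaling $h$, we obtain
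\begin{equation}\label{eq-lipschitz}
\forall h = h^* \in M, \quad \|(U - 1) h \xi\| \leq \frac{2}{\delta} \, \|(\Delta^{1/2} - 1) h \xi\|.
\end{equation}

Suppose that $(1, z_0) \in \Sigma$ with $z_0 \neq 1$, and put $r = |z_0 - 1|/2$. The set
$$V = \big\{ (\lambda, z) \in \R_{>0} \times \bT \ \big| \ |\lambda^{\pm 1/2} - 1| < r\delta/4, \ |z - 1| > r \big\}$$
is a neighborhood of $(1, z_0)$, so it contains $\Sp(x)$ for some nonzero $x \in M$. Since $V = V^{-1}$, it also contains $\Sp(x^*)$. Taking the real or the imaginary part of $x$, we find a nonzero self-adjoint $h \in M$ with $\Sp(h) \subset V$. Then \eqref{eq-lipschitz} gives $r \|h \xi\| \leq \frac r2 \|h \xi\|$, which is absurd.

By Lemma \ref{lem-group}, the first coordinate projection is thus injective on $\Sigma$. It is also a closed map, because $\bT$ is compact. So $\Sigma$ is the graph of a continuous character of a closed subgroup of $\R_{>0}$. Every such character has the form $\lambda \mapsto \lambda^{\ri t}$ with $t \in \R$. The spectral theorem now yields $U = \Delta^{\ri t}$, that is, $\theta = \sigma_t^\varphi$.
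\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lem-generic}, the states that are generic for both $\Theta$ and $\id$ form a dense $G_\delta$ subset of $\cS(M)$. Let $\varphi$ be such a state. It is ergodic by Proposition \ref{prop-ergodic}. Assume that $\Theta(\varphi) = u \varphi u^*$ and put $\theta = \Ad(u^*) \circ \Theta$, so that $\theta(\varphi) = \varphi$.

For $v \in \cU(M)$, we have $\Theta(v \varphi v^*) = w \varphi w^*$ with $w = u \theta(v)$. Therefore $x \in \Ball(M)$ belongs to $K_\Theta(v \varphi v^*)$ if and only if $w^* x v \in M_\varphi = \C 1$. In other words,
$$K_\Theta(v \varphi v^*) = \{c \, u \theta(v) v^* \mid c \in \C, \ |c| \leq 1\}.$$
With $\omega = \varphi(u^* \, \cdot \,)$, it follows that
$$\forall v \in \cU(M), \quad f_{\Theta, \omega}(v \varphi v^*) = |\varphi(\theta(v) v^*)|.$$
The function $f_{\Theta, \omega}$ is continuous at $\varphi$, where it takes the value $1$. In view of \eqref{eq-norm}, condition \eqref{eq-hypothesis} holds for some $\delta > 0$. Theorem \ref{thm-criterion} gives $t \in \R$ with $\theta = \sigma_t^\varphi$, and so $\Theta = \Ad(u) \circ \sigma_t^\varphi$.
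\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
$(\rm i) \Rightarrow (\rm ii)$ Pick a state $\varphi$ as in Theorem \ref{thmB}. Since $\Theta$ is pointwise inner, $\Theta(\varphi) = u \varphi u^*$ for some $u \in \cU(M)$. Hence $\Theta = \Ad(u) \circ \sigma_t^\varphi$ for some $t \in \R$.

$(\rm ii) \Rightarrow (\rm i)$ This direction is classical. Let $\psi$ be a normal state with support $p$. The functional $\Psi = \psi + p^\perp \varphi p^\perp$ is faithful, $p \in M_\Psi$ and $\psi = p \Psi$, so $\sigma_t^\Psi(\psi) = \psi$. By Connes' cocycle theorem \cite[Th\'eor\`eme 1.2.1]{Co72}, $\sigma_t^\varphi$ and $\sigma_t^\Psi$ differ by an inner automorphism. Thus $\Theta = \Ad(w) \circ \sigma_t^\Psi$ for some $w \in \cU(M)$, and $\Theta(\psi) = w \psi w^*$.
\end{proof}

\end{document}
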